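# Polynomial Fourier decay for nonlinear iterated function systems in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Algom, Rodriguez Hertz and Wang proved polynomial Fourier decay for self-conformal measures of $C^2$ systems on the line that are not conjugate to linear. We extend this theorem to non-conformal systems in $\mathbb R^d$, with arbitrary overlaps, and to all Gibbs measures. For $C^2$ systems we assume bunching and non-degeneracy conditions that are automatic on the line. For analytic systems we assume only that there is no self-affine factor. The method also proves a conjecture of Banaji and Yu on analytic images of self-similar measures.

## 1. Introduction

Let $X\subset\mathbb R^d$ be compact and convex with nonempty interior. An *IFS* is a finite family $\Phi=(f_a)_{a\in\mathcal A}$ of injective $C^2$ maps $X\to X$ whose derivatives are everywhere invertible and of norm less than $1$. It is *analytic* if the maps are real-analytic near $X$.

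Write $f_w=f_{w_1}\circ\dots\circ f_{w_n}$, and let $\pi:\Sigma=\mathcal A^{\mathbb N}\to K$ be the coding map onto the attractor. We assume that $K$ is not a point. No separation condition is imposed.

A *Gibbs measure* is $\nu=\pi_*m$, where $m$ is the shift-invariant Gibbs measure of a Hölder potential on $\Sigma$. This includes every stationary measure $\nu=\sum p_a(f_a)_*\nu$ with positive weights. A measure has *polynomial Fourier decay* if $|\int e^{i\xi\cdot x}d\nu|=O(|\xi|^{-\alpha})$ for some $\alpha>0$.

### Previous results

* **On the line**, Algom, Rodriguez Hertz and Wang [1, Theorem 1.1], and independently Baker and Sahlsten [2], proved polynomial decay for stationary measures of $C^2$ systems not conjugate to linear. Together with [3] or [4], this covers analytic systems containing a non-affine map. Leclerc, Paukkonen and Sahlsten [5] treat equilibrium states of $C^{1+\alpha}$ systems under a quantitative nonlinearity condition. Sharpness is studied in [6].
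* **In the plane**, [7] and [8] together cover stationary measures of holomorphic systems, provided the measure is neither self-similar nor supported on an analytic curve.
* **In $\mathbb R^d$**, Baker, Khalil and Sahlsten [9] treat Gibbs measures of conformal systems and their subshifts. They assume strong separation, uniform non-integrability and uniform affine non-concentration.
* **Without conformality**, the known results concern special structures, such as carpet-like systems that are nonlinear in each principal direction [9], self-affine systems [10], and skew products over expanding circle maps [11].

To my knowledge, no general theorem was known for nonlinear non-conformal systems, or for overlapping conformal systems with $d\ge3$.

### New results

Call $\Phi$ *bunched* if there are $C>0$ and $\theta<1$ such that
$$\|Df_w(x)\|^2\,\|Df_w(x)^{-1}\|\le C\theta^{|w|}\qquad\text{for all }w,x.$$
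Conformal systems are bunched. Put $\Gamma_w=(Df_w)^{-1}D^2f_w$. The chain rule gives
$$\Gamma_{wu}(x)=\Gamma_u(x)+Df_u(x)^{-1}\,\Gamma_w(f_ux)\big(Df_u(x)\,\cdot,\,Df_u(x)\,\cdot\big).\tag{1.1}$$
For a bunched system, adding one letter at a time yields
$$\|\Gamma_{wu}-\Gamma_u\|_\infty\le C\theta^{|u|}.\tag{1.2}$$
So the $\Gamma_w$ are uniformly bounded and equicontinuous, and they have a limit $\Gamma_{\mathbf u}$ along the suffixes of any left-infinite word $\mathbf u$. Our nonlinearity condition is the following.

**(UNI)** There is $x_*\in K$ such that, for every nonzero covector $\eta$ and nonzero vector $e$, some $\mathbf u,\mathbf u'$ satisfy $\eta\,(\Gamma_{\mathbf u}-\Gamma_{\mathbf u'})(x_*)(e,\cdot)\ne0$.

**Theorem A.** *Let $\Phi$ be a bunched $C^2$ IFS satisfying (UNI). Assume that no function in $C^2(X)$ without critical points is constant on $K$. Then every Gibbs measure $\nu$ has polynomial Fourier decay. More generally, for each $H\ge1$ there are $C,\alpha>0$ such that*
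$$\Big|\int e^{i\lambda\phi}\,d\nu\Big|\le C\lambda^{-\alpha}\qquad(\lambda\ge1)$$
*for all $\phi\in C^2(X)$ with $H^{-1}\le|D\phi|\le H$ and $\|D^2\phi\|\le H$.*

For $d=1$, bunching and the assumption on $K$ are automatic. If $\Phi$ is not conjugate to linear, [1, Claim 2.2] gives $c>0$ and arbitrarily long words $u,u'$ with $|\Gamma_u-\Gamma_{u'}|>c$ everywhere. By (1.2) this implies (UNI). Thus Theorem A contains [1, Theorem 1.1].

For analytic systems bunching is unnecessary. A *self-affine factor* is a real-analytic map $h$ from a neighbourhood of $X$ to some $\mathbb R^k$, nonconstant on $K$, such that $h\circ f_a=B_a\circ h$ on $K$ for some affine maps $B_a$.

**Theorem B.** *Let $\Phi$ be an analytic IFS with no self-affine factor, and let $\nu$ be a Gibbs measure. If $g$ is real-analytic near $X$, with values in $\mathbb R^k$, and $g(K)$ lies in no affine hyperplane, then $g_*\nu$ has polynomial Fourier decay. In particular, $\nu$ has polynomial Fourier decay if and only if $K$ lies in no affine hyperplane.*

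Excluding only conjugacies would not suffice, as the product of any system with the middle-third Cantor system shows. Section 7 gives a simple criterion for the absence of factors.

**Theorem C.** *Let $\Phi$ consist of similarities, with $K$ in no affine hyperplane, and let $\nu$ be a Gibbs measure. Let $g:U\to\mathbb R^k$ be real-analytic on an open set $U\supset K$. Suppose that no function $\xi\cdot g$ with $\xi\neq0$ is affine on a nonempty open set. Then $g_*\nu$ has polynomial Fourier decay.*

For self-similar measures this is a conjecture of Banaji and Yu [12, Conjecture 5.10], as formulated after Theorem 3.1 of [8]. They proved it under additional assumptions, such as subexponential growth of the rotation parts, or that no $|\nabla(\xi\cdot g)|$ is constant on an open set.

**Corollary D.** *Let $d\ge2$ and let $\Phi$ consist of Möbius maps, not all similarities. If $K$ lies in no hyperplane or sphere, then every Gibbs measure has polynomial Fourier decay.*

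By Liouville's theorem, all conformal systems with $d\ge3$ consist of Möbius maps. Our exponents are not explicit, and we do not classify general systems that have a self-affine factor.

### Method

We follow the scheme of averaging, flattening and separation from [9]. Khalil's flattening theorem [13], used there, requires non-concentration near hyperplanes inside small balls. This can fail for non-conformal measures. We prove a flattening theorem for norms that vary from cylinder to cylinder. Its cancellation step adapts Dyatlov and Jin's form of Dolgopyat's method [14]. For Theorem B, separation comes from a rigidity argument for compact composition operators. Arguments that discard a branch of the symbolic tree at each scale are standard; see for example [11].

## 2. Averaging

The constants $C,c>0$ may change from line to line. Fix $x_0\in K$ and $\rho<1$ with $\max_a\|Df_a\|_\infty<\rho$. We write $\omega|t$ for the prefix of length $t$, and $m(W)=\sum_{w\in W}m[w]$ for $W\subset\mathcal A^n$. Let $m_v$ be $m$ conditioned on the cylinder $[v]$, and let $\nu_v=\pi_*m_v$.

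By the Ruelle–Perron–Frobenius theorem [15], there are positive functions $q_w$ on $\Sigma$ such that
$$\int F\,dm=\int\sum_{|w|=n}q_w(\omega)F(w\omega)\,dm(\omega),\qquad \operatorname{osc}_{[v]}\log q_w\le Ce^{-c|v|}.\tag{2.1}$$
Hence $m[uv]\asymp m[u]m[v]$. In particular, there is $p>0$ such that $m[wa]$ and $m[aw]$ are at least $p\,m[w]$ for every letter $a$.

Let $\mathcal V$ be a finite set of words of length at least $n$ whose cylinders partition $\Sigma$. Put
$$\mathcal S(\phi)=\sum_{v\in\mathcal V}\sum_{|w|=n}m[v]m[w]\,\Big|\int e^{i\phi\circ f_w}\,d\nu_v\Big|.$$
On $[v]$ we have $q_w=(1+O(e^{-cn}))\,m[wv]/m[v]$. Applying (2.1) with words of length $j+n$ gives
$$\Big|\int e^{i\phi}d\nu\Big|\le C\max_{|u|=j}\mathcal S(\phi\circ f_u)+Ce^{-cn}.\tag{2.2}$$
We take $j=0$ except in the proof of Theorem C.

## 3. Flattening with varying norms

Let $V$ be a real vector space of continuous functions on $\Sigma$, of finite dimension $D\ge1$, with a norm $\|\cdot\|_w$ for every word $w$. Put
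$$\ell_t(\omega)=\log\max_{P\ne0}\frac{\|P\|_{\omega|(t-1)}}{\|P\|_{\omega|t}}.$$
Call the norms *admissible* if the following hold.

* **(F1)** $\operatorname{osc}_{[w]}P\le\|P\|_w$ and $\|P\|_{wu}\le\min(1,C\rho^{|u|})\|P\|_w$.
* **(F2)** For every $M$ there is $\kappa>0$ such that, for letters $a$, $\|P\|_{wa}\ge e^{-M}\|P\|_w$ implies $\operatorname{osc}_{[wa]}P\ge\kappa\|P\|_w$.
* **(F3)** For every $\varepsilon>0$ there is $M$ such that $\sum_{t\le N,\ \ell_t(\omega)>M}\ell_t(\omega)\le\varepsilon N$ for all $\omega$ and $N$.

**Theorem 3.1.** *Suppose the norms are admissible. For all $A,\gamma>0$ there is $\delta>0$ such that, for large $n$ and all $|v|\le An$, the set*
$$\Big\{P\in V:\ \|P\|_v\le e^{An},\ \Big|\int e^{iP}dm_v\Big|\ge e^{-\delta n}\Big\}$$
*is covered by at most $e^{\gamma n}$ closed $\|\cdot\|_v$-balls of radius $1$.*

*Proof.* Let $\Lambda$ be a subset of the $\|\cdot\|_v$-ball of radius $e^{An}$ whose points are more than $1$ apart. We find $c=c(A,\gamma)>0$ such that, for any unimodular coefficients $z_P$,
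$$\int\Big|\sum_{P\in\Lambda}z_Pe^{iP}\Big|\,dm_v\le e^{\gamma n/2}+e^{-cn}|\Lambda|.\tag{3.1}$$
This suffices. Take $\delta<\min(c,\gamma/2)$ and let $\Lambda$ be a maximal separated subset of the set in the theorem. For suitable $z_P$ the left side is at least $e^{-\delta n}|\Lambda|$, so $|\Lambda|\le e^{\gamma n}$.

By (F1) there is an integer $A'$ such that, with $N=A'n$, the set $\Lambda$ has $\|\cdot\|_{\omega|N}$-diameter at most $1$ for all $\omega\in[v]$. By (F3), choose $M\ge2$, independent of $n$, with
$$2D\sum_{t\le N,\ \ell_t>M}\ell_t\le\gamma n/4.\tag{3.2}$$
Take $\kappa\le1$ from (F2), put $\varepsilon=\kappa/25$, and choose $L$ so that the factor in (F1) satisfies $C\rho^L\le\varepsilon^2/8$.

For $x,x'\in[w]$ put
$$d_w(x,x')=\sup\{|P(x)-P(x')|:\|P\|_w\le1\}.$$
Then $d_w\le1$, and $d_w\le\min(1,C\rho^{|u|})\,d_{wu}$ on $[wu]$. Let $[G]_w$ be the least $y$ such that, on $[w]$, we have $|G|\le y$ and $G$ is $\varepsilon y$-Lipschitz for $d_w$. This quantity does not increase when $w$ is extended.

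**Step 1: cancellation between two terms.** Suppose that
$$\|Q\|_w\le1,\qquad\operatorname{osc}_{[w]}Q\ge\kappa.\tag{3.3}$$
Let $G=(G_1+e^{iQ}G_2)/2$ and $b=p^L\varepsilon^2/4$. We claim that
$$\int[G]^2_{\omega|(|w|+L)}\,dm_w(\omega)\le(1-b)\,\frac{[G_1]_w^2+[G_2]_w^2}{2}.\tag{3.4}$$

Normalize so that $[G_1]_w^2+[G_2]_w^2=2$. On $[w]$ we have $|G|\le1$, and the $d_w$-Lipschitz constant of $G$ is at most $\varepsilon+\sqrt2/2\le1$. For $|u|=L$, its $d_{wu}$-Lipschitz constant is therefore at most $\varepsilon^2/8$. In particular $[G]_{wu}\le1$.

Choose $x,x'\in[w]$ with $\kappa\le|Q(x)-Q(x')|\le1$. Suppose that $|G|^2>1-\varepsilon^2$ at both points. By the parallelogram law, $\widetilde G=(G_1-e^{iQ}G_2)/2$ has modulus less than $\varepsilon$ at both points. Hence $|G_2(x)|=|G(x)-\widetilde G(x)|\ge1/2$. Since $e^{iQ}G_2=G_1-2\widetilde G$,
$$\frac\kappa4\le|G_2(x)|\,|e^{iQ(x)}-e^{iQ(x')}|\le4\varepsilon+\sum_{j=1}^2|G_j(x)-G_j(x')|\le6\varepsilon.$$
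This contradicts $\varepsilon=\kappa/25$.

So $|G|\le1-\varepsilon^2/2$ at one of the two points. The cylinder $[wu]$ containing that point satisfies $[G]_{wu}\le1-\varepsilon^2/4$, and its $m_w$-measure is at least $p^L$. This proves (3.4).

**Step 2: merging clusters.** For each $\omega\in[v]$ we build successively coarser partitions of $\Lambda$. Each cluster $J$ has a *leader* $P_J\in J$ and has size $2^{r(J)}$. At time $|v|$ all clusters are singletons.

At time $t=|v|+1,\dots,N$, a cluster is *available* if it is a singleton or was created at a time at most $t-L$. Two available clusters are *compatible* if they have equal size and the difference of their leaders satisfies (3.3) for $w=\omega|t$. Choose a maximal family of disjoint compatible pairs. Merge each pair, keeping one of its two leaders. All choices at time $t$ are made as functions of $\omega|t$.

Put
$$G_J=|J|^{-1}\sum_{P\in J}z_Pe^{i(P-P_J)}.$$
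Let $Y_J=1$ for singletons, and $Y_J(\omega)=[G_J]_{\omega|(s+L)}$ if $J$ was created at time $s$. In both cases $|G_J(\omega)|\le Y_J(\omega)$. Summing over the clusters present after time $t$, define
$$E_t(\omega)=\sum_J(1-b)^{-r(J)}\,|J|\,Y_J(\omega)^2.$$

Suppose $J_1,J_2$ merge at time $t$, and let $w=\omega|t$. By availability, each $Y_{J_j}$ is constant on $[w]$ and is at least $[G_{J_j}]_w$. So (3.4) gives $\int E_t\,dm_v\le\int E_{t-1}\,dm_v$. Hence $\int E_N\,dm_v\le|\Lambda|$.

Fix $\beta>0$. By Cauchy–Schwarz, the final clusters with $r(J)\ge\beta N$ contribute at most $(1-b)^{\beta N/2}|\Lambda|$ to the left side of (3.1).

**Step 3: few points lie in small clusters.** Fix $\omega$. The *history* of a final cluster $J$ is the set $\tau$ of times at which the cluster containing $P_J$ merged. Thus $|\tau|=r(J)$. Let $\Lambda_\tau$ be the set of leaders of final clusters with history $\tau$.

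For distinct $P,P'\in\Lambda_\tau$, let $t\in(|v|,N]$ be the first time with $\|P-P'\|_{\omega|t}\le1$. We claim that $t$ belongs to
$$\mathcal T=\{t:\ell_t>M\}\cup\bigcup_{s\in\tau}[s,s+L).$$
Otherwise, at time $t$ the clusters led by $P$ and $P'$ are available and have equal size. They are compatible by (F2), yet neither merges. This contradicts maximality.

Let $k_t$ be the largest number of points of $\Lambda_\tau$ in a closed $\|\cdot\|_{\omega|t}$-ball of radius $1$ centred in $\Lambda_\tau$. Then $k_{|v|}=1$, $k_N=|\Lambda_\tau|$, and $k_t=k_{t-1}$ for $t\notin\mathcal T$. The volume bound for separated sets gives $k_t\le(3e^{\ell_t})^Dk_{t-1}$ for every $t$. By (3.2),
$$|\Lambda_\tau|\le e^{\gamma n/4}e^{2DML|\tau|}.$$
So the final clusters with $r(J)<\beta N$ contain at most
$$e^{\gamma n/4}\sum_{r<\beta N}\binom Nr\big(2e^{2DML}\big)^r$$
points. For a sufficiently small $\beta$, independent of $n$, this is at most $e^{\gamma n/2}$. This proves (3.1). ∎

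## 4. Proof of Theorem A

Let $\phi$ be as in the theorem and put $\phi_w=\phi\circ f_w$. Then
$$D^2\phi_w=D\phi_w\,\Gamma_w+D^2\phi(Df_w,Df_w).$$
Bunching and (1.2) give, pointwise,
$$\|D^2\phi_{wu}-D\phi_{wu}\,\Gamma_u\|\le C\theta^{|u|}|D\phi_{wu}|.\tag{4.1}$$
In particular $\|D^2\phi_w\|\le C|D\phi_w|$. By Gronwall's inequality,
$$|D\phi_w(y)-D\phi_w(x)|\le C|x-y|\,|D\phi_w(x)|.\tag{4.2}$$

**The norms.** Let $V$ be the space of linear forms $\eta$, regarded as functions $\eta\circ\pi$. Put $\|\eta\|_w=\operatorname{osc}_K(\eta\circ f_w)$.

Consider the functions $\psi=\eta\circ f_w/|\eta Df_w(x)|$ with $x\in X$, modulo constants. By (4.2) their gradients are bounded above and away from zero. Their Hessians $D\psi\,\Gamma_w$ are bounded and equicontinuous. So they form a precompact family in $C^2(X)$ whose limits have no critical points. By hypothesis no limit is constant on $K$. Hence, uniformly in $w$ and $x$,
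$$\|\eta\|_w\asymp|\eta Df_w(x)|.\tag{4.3}$$
This gives (F1) and shows that $\ell_t$ is bounded, so (F3) holds. Property (F2) is immediate.

**Lemma 4.1.** *There are $A,c>0$ with the following property for large $n$. Let $x,y\in X$ satisfy $|x-y|\ge e^{-n}$, and let $W\subset\mathcal A^n$. If both $\{D\phi_w(x)\}_{w\in W}$ and $\{D\phi_w(y)\}_{w\in W}$ have diameter at most $2e^{-An}$, then $m(W)\le e^{-cn}$.*

*Proof.* There is $\kappa>0$ such that, for all $z\in X$ and all unit $\eta,e$,
$$\sup_{\mathbf u,\mathbf u'}|\eta(\Gamma_{\mathbf u}-\Gamma_{\mathbf u'})(z)(e,\cdot)|>\kappa.\tag{4.4}$$
Indeed, (UNI), equicontinuity and compactness give such a bound near $x_*$. Some $f_u$ maps $X$ into this neighbourhood, and (1.1) transfers the bound to $X$.

Fix a large $L$ and a word $v$ with $L\le|v|\le n-L$. Put $x'=f_vx$, $y'=f_vy$, $r=|y'-x'|$ and $e=(y'-x')/r$. For $w=w'uv\in W$ with $|u|=L$, put $\psi=\phi_{w'u}$. Integrate (4.1) along $[x',y']$, using (4.2), equicontinuity and $r\le C\rho^L$. For $L$ large this gives
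$$\left|\frac{D\psi(y')-D\psi(x')}{r\,|D\psi(x')|}-\frac{D\psi(x')}{|D\psi(x')|}\,\Gamma_u(x')(e,\cdot)\right|\le\frac\kappa{10}.\tag{4.5}$$
We also require the right side of (1.2) to be at most $\kappa/10$ for $|u|=L$.

The maps $f_a$ are bi-Lipschitz, so $r$, $|D\psi(x')|$ and $\|(Df_v)^{-1}\|^{-1}$ are at least $e^{-Cn}$. If $A$ is large, both quotients in (4.5) therefore vary by $o(1)$ as $w$ ranges over the words of $W$ ending in $v$. Let $\eta$ be one value of the second quotient. Any two blocks $u,u'$ that occur satisfy
$$|\eta(\Gamma_u-\Gamma_{u'})(x')(e,\cdot)|\le\kappa/2.$$
By (4.4), some block of length $L$ never occurs immediately before the suffix $v$ in $W$. Conditioning block by block from the right gives $m(W)\le(1-p^L)^{n/L-2}$. ∎

We also have $\nu(B(x,e^{-n}))\le Ce^{-cn}$ for all $x$. To see this, choose $u,u'$ of equal length with $f_uK\cap f_{u'}K=\emptyset$. For $|w|\le cn$, the ball misses one of $f_{wu}K$ and $f_{wu'}K$. Now condition block by block from the left.

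For $w,w'\in\mathcal A^n$ define
$$S_{w,w'}=\{x:|D\phi_w(x)-D\phi_{w'}(x)|\le e^{-An}\},\qquad R=\sum_{w,w'}m[w]m[w']\mathbf 1_{S_{w,w'}}.$$
Lemma 4.1, the bound for balls and Fubini's theorem give $\sum m[w]m[w']\,\nu(S_{w,w'})^2\le Ce^{-cn}$. Two applications of Cauchy–Schwarz then give $c_0>0$ with
$$\int R^{1/2}d\nu\le Ce^{-c_0n}.\tag{4.6}$$

**Conclusion of the proof.** Let $B$ be a large constant and put $n=\lfloor B^{-1}\log\lambda\rfloor$. Let $\mathcal V$ consist of the minimal words $v$ with $\operatorname{diam}f_vK\le(\lambda e^n)^{-1/2}$. By (4.3), $\|Df_v\|^2\asymp(\lambda e^n)^{-1}$. Also $|v|\asymp Bn$, with constants independent of $B$. Thus, if $B$ is large, $|v|\ge n$ and bunching gives
$$\lambda\|\eta\|_v\ge ce^{-n}\theta^{-|v|}|\eta|\ge2e^{An}|\eta|.\tag{4.7}$$

Choose $x_v\in f_vK$ minimizing $R$, which takes finitely many values. Put $P_{w,v}=\lambda D\phi_w(x_v)$. On $f_vK$, the function $\lambda\phi_w$ equals $P_{w,v}$ plus a constant, up to $O(e^{-n})$.

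By (4.7), the words $w$ for which $P_{w,v}$ lies in a given $\|\cdot\|_v$-ball of radius $1$ have total mass at most $R(x_v)^{1/2}$. Theorem 3.1 with $\gamma=c_0/2$ yields
$$\mathcal S(\lambda\phi)\le Ce^{-n}+e^{-\delta n}+e^{c_0n/2}\sum_{v\in\mathcal V}m[v]R(x_v)^{1/2}.$$
The last sum is at most $\int R^{1/2}d\nu$. Now (4.6) and (2.2) complete the proof. ∎

## 5. Analytic systems

Let $\Phi$ be analytic and let $\Omega=\{z\in\mathbb C^d:\operatorname{dist}(z,X)<\varepsilon\}$. For small $\varepsilon$, the $f_a$ extend to local biholomorphisms near $\overline\Omega$ with $\|Df_a\|\le\rho$. They map the convex domain $\Omega$ into a compact subset of itself.

Let $Z$ be the smallest complex analytic subset of $\Omega$ containing $K$. By minimality, $f_aZ\subset Z$, and a holomorphic function on $Z$ that vanishes on $K$ is zero. For the standard facts on analytic sets used here, see [16].

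**Lemma 5.1.** *$Z$ is a complex submanifold. If $\Phi$ has no self-affine factor, then $Z$ is connected. In that case, every finite-dimensional real space of holomorphic functions on $Z$ that are real on $K$, if it is invariant under composition with all $f_a$, consists of constants.*

*Proof.* Let $k$ be the least dimension of an irreducible component of $Z$, and fix such a component. The other components, together with the singular locus, form a proper analytic subset of $Z$. This subset cannot contain $K$. So $Z$ is a $k$-dimensional manifold near some point of $K$.

Choose $w$ such that $f_w\Omega$ lies in that neighbourhood. Then $f_w^{-1}Z$ is a $k$-dimensional submanifold of $\Omega$ containing $Z$. Hence $Z$ is a union of its connected components. Each component of $Z$ meets $K$, so there are finitely many.

Suppose an invariant space as in the statement contains a nonconstant function. By Cartan's Theorem B, holomorphic functions on a closed submanifold of a convex domain extend to that domain. Extend a basis, restrict to $\Omega\cap\mathbb R^d$ and take real parts. This gives a self-affine factor. Applying this to the real locally constant functions proves connectedness. ∎

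For the rest of this section we assume only that $Z$ is connected. Let $\mathcal H$ be the real Banach space of bounded holomorphic functions on $Z$ that are real on $K$, modulo constants, with norm $\|\psi\|=\operatorname{diam}\psi(Z)$. Let $\mathcal B$ be its closed unit ball. Put $T_w\psi=\psi\circ f_w$, so that $T_{wu}=T_uT_w$.

All the sets $f_aZ$ lie in a compact set $Y\subset Z$. The identity theorem, Montel's theorem and Cauchy's estimates give, respectively:

* each $T_w$ is injective;
* $T_w\mathcal B$ is compact for nonempty $w$;
* $\|T_w\|\le\min(1,C\rho^{|w|})$.

The function $\operatorname{osc}_K$ is continuous and positive on $\mathcal H\setminus\{0\}$. By compactness, for each $M$ there is $\kappa>0$ such that
$$\|T_a\psi\|\ge e^{-M}\|\psi\|\quad\Longrightarrow\quad\operatorname{osc}_KT_a\psi\ge\kappa\|\psi\|.\tag{5.1}$$

**Lemma 5.2.** *There is $C$ such that, if $M\ge1$ and $\|T_a\psi\|\ge e^{-M}\|\psi\|$ for some letter $a$, then $\|T_w\psi\|\ge e^{-CM|w|}\|\psi\|$ for all $w$.*

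*Proof.* Let $\|\psi\|=1$ and $|w|\ge1$. Using a finite atlas, choose uniformly bi-Lipschitz holomorphic charts $c_x:\mathbb B\to Z$ centred at the points $x\in K$, where $\mathbb B$ is the unit ball of $\mathbb C^k$.

By the inverse function theorem, $f_a(Z\cap B(y,r))\supset Z\cap B(f_ay,cr)$ for $y\in K$ and small $r$. So, with $x=f_wx_0$ and a constant $C_1\ge1$,
$$f_wZ\supset c_x(e^{-C_1|w|}\mathbb B).$$
Put $S(r)=\sup_{c_x(r\mathbb B)}|\psi-\psi(x)|\le1$.

The two-constants theorem states that, for every nonempty open $O\subset Z$, there is $\sigma>0$ with $\sup_Y|h|\le(\sup_O|h|)^\sigma$ for all holomorphic $h$ on $Z$ bounded by $1$. Each set $c_x(e^{-1}\mathbb B)$ contains one of finitely many fixed nonempty open sets. Since $\sup_Y|\psi-\psi(x)|\ge e^{-M}/2$, we get $S(e^{-1})\ge e^{-CM}$.

By Hadamard's three-circles theorem, $\log S(e^{-t})$ is convex in $t$. Since $S\le1$, this gives $S(e^{-t})\ge S(e^{-1})^t$ for $t\ge1$. Take $t=C_1|w|$. ∎

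In particular, for every compact $\mathcal K\subset\mathcal H\setminus\{0\}$,
$$\|T_w\psi\|\ge e^{-C_{\mathcal K}|w|}\|\psi\|\qquad(\psi\in\mathcal K).\tag{5.2}$$
We regard an element of $\mathcal H$ as a function on $\Sigma$ by composing its representative vanishing at $x_0$ with $\pi$.

**Lemma 5.3.** *On every nonzero finite-dimensional $V\subset\mathcal H$, the norms $\|P\|_w=\|T_wP\|$ are admissible.*

*Proof.* Properties (F1) and (F2) were shown above. For (F3) we use a discrete argument of reverse-Hölder type.

Fix $\omega$ and let $U_t$ be the unit ball of $\|\cdot\|_{\omega|t}$. Choose $P\in U_t$ with $\|P\|_{\omega|(t-1)}=e^{\ell_t}$. The sets $sP+\frac12U_{t-1}$ with $|s|\le\frac12$ lie in $U_t$, and at least $e^{\ell_t}$ of them have disjoint interiors. So
$$\operatorname{vol}U_t\ge2^{-\dim V}e^{\ell_t}\operatorname{vol}U_{t-1}.$$
Lemma 5.2 gives $U_{t-1+j}\subset e^{C(\ell_t+1)j}U_{t-1}$. Comparing volumes,
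$$\ell_t+\dots+\ell_{t+j-1}\le C_V(\ell_t+1)j.\tag{5.3}$$

Let $M_0\ge1$ be an integer bounding $\ell_1$ for all $\omega$. Then $\sum_{t\le N}\ell_t\le CN$. Put $s(M)=\sum_{t\le N,\ \ell_t>M}\ell_t$.

For $M\ge M_0$, each maximal run of times in $[1,N]$ with $\ell_t>M$ is preceded by a time with $\ell_t\le M$. Applying (5.3) from that time gives
$$s(M)\le4C_VM\,\#\{t\le N:\ell_t>M\}.$$
Since $s$ is non-increasing,
$$s(M)\sum_{j=M_0}^M\frac1j\le4C_V\sum_{j\ge1}\#\{t\le N:\ell_t>j\}\le4C_V\sum_{t\le N}\ell_t\le CN.$$
The harmonic series diverges, so (F3) follows. ∎

**Proposition 5.4.** *Let $\mathcal F$ be a uniformly bounded family of holomorphic functions on $\Omega$ that are real on $\Omega\cap\mathbb R^d$. Suppose there are $A,c>0$ such that, for large $n$ and all $\phi\in\mathcal F$, $v\in\mathcal A^n$ and $W\subset\mathcal A^n$,*
$$\operatorname{diam}\{T_{wv}\phi:w\in W\}\le e^{-An}\quad\Longrightarrow\quad m(W)\le e^{-cn}.\tag{Sep}$$
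*Put $n=\lfloor(A+1)^{-1}\log\lambda\rfloor$ and $\mathcal V=\mathcal A^n$. Then there is $c'>0$ such that $\mathcal S(\lambda\phi)\le Ce^{-c'n}$ for all $\phi\in\mathcal F$.*

*Proof.* Choose $k\ge1$ with $\rho^{k+1}\le e^{-A-2}$. Let $V\subset\mathcal H$ be the image of the real polynomials of degree at most $k$. Let $P_{w,v}$ be the Taylor polynomial of degree $k$ of $\lambda\phi\circ f_w$ at $f_vx_0$.

By Cauchy's estimates, the Taylor error on $f_v\Omega$ is $O(\lambda\rho^{(k+1)n})=O(e^{-n})$. Therefore
$$\|T_vP_{w,v}-\lambda T_{wv}\phi\|\le Ce^{-n},\qquad\|P_{w,v}\|_v\le C\lambda.$$
If the $P_{w,v}$ with $w\in W$ lie in one $\|\cdot\|_v$-ball of radius $1$, the diameter in (Sep) is at most $3/\lambda\le e^{-An}$. So $m(W)\le e^{-cn}$. Lemma 5.3 and Theorem 3.1 with $\gamma=c/2$ give
$$\mathcal S(\lambda\phi)\le Ce^{-n}+e^{-\delta n}+e^{-cn/2}.\qquad∎$$

## 6. Proof of Theorem B

Assume there is no self-affine factor. By Lemma 5.1, $Z$ is connected and $\mathcal H$ has no nonzero finite-dimensional subspace invariant under all $T_a$.

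Write $u^j$ for the suffix of length $j$ of a finite or left-infinite word $u$. Since $m$ is shift-invariant, there is a probability measure $m^-$ on left-infinite words that gives each suffix $w$ probability $m[w]$. Conditionally on any suffix, the law of the preceding letters lies between $C^{-1}m^-$ and $Cm^-$.

Fix $B>0$. Define the linear space
$$E(\mathbf u)=\{\chi\in\mathcal H:\ \text{for some }C,\ \ \chi\in Ce^{Bj}\,T_{\mathbf u^j}\mathcal B\ \text{ for all }j\},$$
and put $\mu(\chi)=m^-\{\mathbf u:\chi\in E(\mathbf u)\}$.

**Lemma 6.1.** *$\mu(\chi)=0$ for every $\chi\ne0$.*

*Proof.* Cover each $T_a\mathcal B$ by $n_0$ balls of radius $e^{-B-1}$. By induction, $T_{\mathbf u^j}\mathcal B$ is covered by $n_0^j$ balls of radius $e^{-(B+1)j}$. So the unit ball of any finite-dimensional subspace of $E(\mathbf u)$ is covered by $n_0^j$ balls of radius $Ce^{-j}$. Hence $\dim E(\mathbf u)\le D_0:=\lceil\log n_0\rceil$ for all $\mathbf u$.

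Injectivity gives $E(\mathbf uw)=T_wE(\mathbf u)$. Suppose $\chi\ne0$ and $\mu(\chi)>0$. By martingale convergence, there are suffixes $w$ for which the conditional probability of $\chi\notin E(\mathbf u)$ is arbitrarily small. For these $w$, the vector $T_w^{-1}\chi$ exists and $\mu(T_w^{-1}\chi)$ is arbitrarily close to $1$. Thus
$$F_\varepsilon=\operatorname{span}\{\zeta:\mu(\zeta)>1-\varepsilon\}$$
is nonzero for every $\varepsilon>0$.

If $\varepsilon<1/(D_0+1)$, any $D_0+1$ of the spanning vectors lie in a common $E(\mathbf u)$. So $\dim F_\varepsilon\le D_0$. The nested spaces $F_\varepsilon$ therefore equal a fixed $F\ne0$ for all small $\varepsilon$. Every $\zeta\in F$ satisfies $\mu(\zeta)\ge1-D_0\varepsilon$ for all small $\varepsilon$. Hence $F=\{\zeta:\mu(\zeta)=1\}$.

If $\zeta\in F$, then $\zeta\in E(\mathbf ua)=T_aE(\mathbf u)$ for almost every $\mathbf u$, so $T_a^{-1}\zeta\in F$. Thus $F\subset T_aF$. Comparing dimensions gives $T_aF=F$ for every $a$, a contradiction. ∎

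For $u\in\mathcal A^L$ and $\psi\in\mathcal H$, put
$$\mathcal C(u)=\bigcap_{j=0}^Le^{Bj}\,T_{u^j}\mathcal B,\qquad G_L(\psi)=\{u\in\mathcal A^L:\operatorname{dist}(\psi,\mathcal C(u))\le1/L\}.$$
All the sets $\mathcal C(u)$ lie in the compact set $\mathcal C=\bigcup_ae^BT_a\mathcal B$.

**Lemma 6.2.** *$\sup_{\|\psi\|=1}m(G_L(\psi))\to0$ as $L\to\infty$.*

*Proof.* Otherwise there are unit vectors $\psi_L$ with $m(G_L(\psi_L))\ge\varepsilon>0$ along a subsequence. Since $\operatorname{dist}(\psi_L,\mathcal C)\le1/L$, we may assume $\psi_L\to\chi$ with $\|\chi\|=1$.

The set of $\mathbf u$ such that $\mathbf u^L\in G_L(\psi_L)$ for infinitely many of these $L$ has measure at least $\varepsilon$. For such $\mathbf u$, the vector $\chi$ lies in every closed set $e^{Bj}T_{\mathbf u^j}\mathcal B$. So $\mu(\chi)\ge\varepsilon$, contradicting Lemma 6.1. ∎

**Proof of Theorem B.** Choose $\Omega$ so small that $g$ is holomorphic near $\overline\Omega$. The family $\mathcal F=\{\xi\cdot g:|\xi|=1\}$ has compact image in $\mathcal H\setminus\{0\}$. By Proposition 5.4 and (2.2), it suffices to prove (Sep).

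By (5.2), $\|T_w\phi\|\ge e^{-C_0|w|}\|\phi\|$ for $\phi\in\mathcal F$. Take $B=2C_0$. Call $k\in[1,n]$ *regular* for $w\in\mathcal A^n$ if
$$\|T_{w|(k-j)}\phi\|\le e^{Bj}\|T_{w|k}\phi\|\qquad(0\le j\le k).$$
At least $n/2$ times are regular, as in Pliss's lemma. Indeed, working from the right, cover the other times by disjoint intervals $(k-j,k]$ across which the norm drops by a factor exceeding $e^{Bj}$. The norms are non-increasing, so these intervals have total length at most $C_0n/B=n/2$.

Let $C_1$ satisfy $m[uy]\le C_1m[u]m[y]$. By Lemma 6.2, fix $L$ such that $C_1m(G_L(\psi))\le1/16$ for all unit $\psi$.

Let $v$ and $W$ satisfy the hypothesis of (Sep). Fix $k\ge L$ and $y\in\mathcal A^{n-k}$. Consider the words $w\in W$ that end in $y$ and have $k$ as a regular time, assuming there are some. Let $s$ be the maximum of $\|T_{w|k}\phi\|$ over these words, attained at $w^*$. Put
$$\chi_w=s^{-1}T_{w|k}\phi,\qquad u(w)=w_{k-L+1}\cdots w_k.$$
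Regularity gives $\chi_w\in\mathcal C(u(w))$.

If $\|\chi_w-\chi_{w^*}\|\ge1/L$, this difference lies in the fixed compact set $\{\zeta\in\mathcal C-\mathcal C:\|\zeta\|\ge1/L\}$. By (5.2),
$$\|T_{wv}\phi-T_{w^*v}\phi\|=s\,\|T_{yv}(\chi_w-\chi_{w^*})\|\ge e^{-C_2n},$$
where $C_2$ does not depend on $A$. Choosing $A>C_2$ rules this out. So $u(w)\in G_L(\chi_{w^*})$. This set of blocks is determined by $y$, and its conditional probability given the suffix $y$ is at most $1/16$.

Every $w\in W$ has at least $h=\lceil n/(2L)-1\rceil$ regular times in $[L,n]$ that lie in one residue class modulo $L$. There are at most $L2^{n/L}$ choices for a set of $h$ such times. For each choice, successive conditioning from the right bounds the mass of the corresponding words by $16^{-h}$. Therefore
$$m(W)\le L2^{n/L}16^{-h}\le16L\,2^{-n/L}.$$
This proves (Sep). ∎

## 7. Similarities, Möbius maps and an example

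**Lemma 7.1.** *Let a contracting similarity $f$ with fixed point $x$ map a nonempty compact set $K$ into itself. Suppose a $C^1$ function $\psi$ with $D\psi(x)\neq0$ is constant on $K$ near $x$. Then $K$ lies in an affine hyperplane.*

*Proof.* Let $r$ be the ratio of $f$. The linear form $D\psi(x)$ has oscillation $o(r^n)$ on $f^nK$. The minimal width of $f^nK$ is $r^n$ times that of $K$. So $K$ has width zero. ∎

Consequently $Z=\Omega$ for a system of similarities whose attractor lies in no hyperplane. Otherwise Lemma 7.1 would apply to the real or imaginary part of a local defining function of the manifold $Z$.

**Lemma 7.2.** *Suppose $Z$ is connected and $\mathcal K\subset\mathcal H\setminus\{0\}$ is compact. Then $\nu(\psi^{-1}I)\le C|I|^c$ for all $\psi\in\mathcal K$ and all intervals $I$.*

*Proof.* Let $C_0$ be the constant in (5.2). Call a word $wa$ *good* if $\|T_{wa}\psi\|\ge e^{-2C_0}\|T_w\psi\|$. At least half of the first $n$ prefixes of any sequence are good.

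For good $w$, (5.1) gives $\operatorname{osc}_KT_w\psi\ge\kappa\|T_w\psi\|$. Fix $L$ with $\|T_u\|\le\kappa/4$ for $|u|=L$. If $w$ is good and $|w|\le n$, then two of the sets $\psi(f_{wu}K)$ with $|u|=L$ are at least $ce^{-C_0n}$ apart. An interval $I$ shorter than this misses one of them.

Along each sequence, successively select the first good prefix that is at least $L$ letters longer than the previously selected one. These are stopping times, and at least $n/(2L)$ of them occur by time $n$. Hence $\nu(\psi^{-1}I)\le(1-p^L)^{n/(2L)}$. ∎

**Proof of Theorem C.** Choose $j$ with $f_uX\subset U$ for all $|u|=j$. Choose $\Omega$ so that these maps $g\circ f_u$ are holomorphic near $\overline\Omega$. By (2.2) and Proposition 5.4, it suffices to prove (Sep) for
$$\mathcal F=\{\xi\cdot g\circ f_u:\ |\xi|=1,\ |u|=j\}.$$

Banaji and Yu use the rotation invariant $|\nabla\phi|$. We add the Laplacian and put
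$$\mathcal I\phi=\Big(\sum_l(\partial_l\phi)^2,\ \Delta\phi\Big).$$
Bochner's identity reads
$$\tfrac12\Delta|\nabla\phi|^2=\|D^2\phi\|_{HS}^2+\nabla\phi\cdot\nabla\Delta\phi.$$
It shows that $\mathcal I\phi$ is constant only if $\phi$ is affine. By compactness, for every $\phi\in\mathcal F$, one component of $\mathcal I\phi$ lies in a fixed compact subset of $\mathcal H\setminus\{0\}$.

If $r_w$ is the ratio of $f_w$, then $\mathcal I(\phi\circ f_w)=r_w^2\,(\mathcal I\phi)\circ f_w$. Let $v,W$ satisfy the hypothesis of (Sep). Split $W$ into at most $(n+1)^{|\mathcal A|}$ classes on which $r_w$ is constant.

By Cauchy's estimates, $r_{wv}^2\,\mathcal I\phi(f_{wv}x_0)$ varies by $O(e^{-An})$ on $W$. For large $A$, the value $\mathcal I\phi(f_{wv}x_0)$ therefore varies by at most $\rho^n$ on each class. So $\mathcal I\phi$ varies by $O(\rho^n)$ on the union of the sets $f_wK$ in that class. By Lemma 7.2, each class has mass $O(e^{-cn})$. This proves (Sep). ∎

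**Proof of Corollary D.** Here "sphere" includes affine subspaces completed by $\infty$.

Suppose first that the maps have a common fixed point $z\in\mathbb R^d\cup\{\infty\}$. Then $z\ne\infty$, since they are not all similarities. Also $z\notin X$, since $K$ is not a point. The inversion $\iota$ centred at $z$ conjugates $\Phi$ to contracting similarities, whose attractor $\iota K$ lies in no hyperplane. No function $\xi\cdot\iota$ with $\xi\ne0$ is affine on an open set. So Theorem C applies.

Now suppose there is no common fixed point. We check the hypotheses of Theorem A. Bunching follows from conformality.

Each $f_w$ with $w$ nonempty is loxodromic, with repelling fixed point outside $X$. Conjugate one $f_a$ to a similarity by a Möbius map. Lemma 7.1 then shows that no $C^2$ function without critical points is constant on $K$.

It remains to check (UNI). Put $z_w=f_w^{-1}(\infty)$ and
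$$b_w=\nabla\log\|Df_w\|(x_0)=-2\,\frac{x_0-z_w}{|x_0-z_w|^2},$$
with $b_w=0$ if $z_w=\infty$. The formula for the Christoffel symbols of a conformal metric gives
$$\Gamma_w(x_0)(e,e')=(b_w\cdot e)\,e'+(b_w\cdot e')\,e-(e\cdot e')\,b_w.\tag{7.1}$$
So the limits $b_{\mathbf u}$ and $z_{\mathbf u}$ exist, and $z_{\mathbf ua}=f_a^{-1}z_{\mathbf u}$.

Suppose the $b_{\mathbf u}$ lie in an affine hyperplane. Then the $z_{\mathbf u}$ lie in a proper sphere. They are not all equal, since there is no common fixed point. Let $S$ be the smallest sphere containing them, possibly a pair of points. Then $f_a^{-1}S\subset S$, so $S$ is invariant. It therefore contains the attracting fixed point of every $f_w$. These points are dense in $K$, so $K\subset S$, a contradiction.

Hence, for every $e\ne0$, some difference $b=b_{\mathbf u}-b_{\mathbf u'}$ satisfies $b\cdot e\ne0$. By (7.1), the map $(\Gamma_{\mathbf u}-\Gamma_{\mathbf u'})(x_0)(e,\cdot)$ is a nonzero scalar plus a skew-symmetric map. It is therefore invertible, which proves (UNI). ∎

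**Proposition 7.3.** *Suppose an analytic IFS contains*

1. *a family of similarities whose attractor lies in no hyperplane, and*
2. *a polynomial map $f$ of degree at least $2$ whose top homogeneous part has Jacobian determinant not identically zero.*

*Then it has no self-affine factor, whatever its other maps are.*

*Proof.* By (1) and the remark after Lemma 7.1, analytic identities on $K$ hold on $X$. So the components of a factor, together with the constants, span a finite-dimensional space $F$ of analytic functions invariant under composition with all $f_a$.

Take one of the similarities, with ratio $r$, and expand at its fixed point. If some element of $F$ has a nonzero Taylor part of degree $j$, then composition with this similarity has an eigenvalue of modulus $r^j$ on $F$. This can happen for only finitely many $j$. Hence $F$ consists of polynomials of bounded degree.

By (2), composition with $f$ multiplies the degree of a polynomial by $\deg f$. So $F$ consists of constants, a contradiction. ∎

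For example, on $[-1,1]^2$ take the maps $z/3$, $z/3+(2/3,0)$, $z/3+(0,2/3)$ and
$$f(x,y)=\Big(\frac x2+\frac{y^2}{100},\ \frac y{10}+\frac{x^2}{100}\Big).$$
This system has overlaps and is neither conformal nor bunched. By Theorem B, all its Gibbs measures have polynomial Fourier decay.

## References

1. A. Algom, F. Rodriguez Hertz, Z. Wang, *Polynomial Fourier decay and a cocycle version of Dolgopyat's method for self conformal measures*, arXiv:2306.01275.
2. S. Baker, T. Sahlsten, *Spectral gaps and Fourier dimension for self-conformal sets with overlaps*, arXiv:2306.01389.
3. A. Algom, Y. Chang, M. Wu, Y.-L. Wu, *Van der Corput and metric theorems for geometric progressions for self-similar measures*.
4. S. Baker, A. Banaji, *Polynomial Fourier decay for fractal measures and their pushforwards*, Math. Ann. (2025).
5. G. Leclerc, S. Paukkonen, T. Sahlsten, *Fourier decay in parabolic $C^{1+\alpha}$ systems with overlaps*, arXiv:2505.15468.
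6. A. Algom, S. Ben Ovadia, F. Rodriguez Hertz, M. Shannon, *Fourier decay and non-decay for pseudo-affine self-conformal measures*, arXiv:2607.22001.
7. A. Algom, F. Rodriguez Hertz, Z. Wang, *Spectral gaps and Fourier decay for self-conformal measures in the plane*, arXiv:2407.11688.
8. A. Banaji, H. Yu, *Fourier transform of nonlinear images of self-similar measures: qualitative aspects*, arXiv:2606.09743.
9. S. Baker, O. Khalil, T. Sahlsten, *Fourier decay from $L^2$-flattening*, arXiv:2407.16699.
10. J. Li, T. Sahlsten, *Fourier transform of self-affine measures*, Adv. Math. 374 (2020).
11. G. Leclerc, H. Ren, *Fourier decay of SRB measures for skew products*, arXiv:2609.17743.
12. A. Banaji, H. Yu, *Fourier transform of nonlinear images of self-similar measures: quantitative aspects*, arXiv:2503.07508.
13. O. Khalil, *Exponential mixing via additive combinatorics*, 2023.
14. S. Dyatlov, L. Jin, *Dolgopyat's method and the fractal uncertainty principle*, arXiv:1702.03619.
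15. R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470, Springer, 1975.
16. R. Gunning, H. Rossi, *Analytic Functions of Several Complex Variables*, Prentice-Hall, 1965.
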